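\documentclass[letterpaper,oneside]{amsart}
\usepackage[parfill]{parskip}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\Sym}{\mathcal{S}}
\newcommand{\pb}{{}^{p}b}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\tsc}{\underline{c}}
\newcommand{\Ta}{T^{\mathrm{an}}}
\newcommand{\Tc}{T^{\mathrm{can}}}
\newcommand{\Til}{\mathsf{T}}
\newcommand{\tree}{\mathfrak{T}_p}
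\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\IC}{\mathrm{IC}}
\DeclareMathOperator{\Dom}{Dom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\Des}{Des}
\newcommand{\floor}[1]{\left\lfloor #1\right\rfloor}
\newcommand{\ceil}[1]{\left\lceil #1\right\rceil}

\title[$p$-cells and tilting modules via AMBC]{$p$-cells of affine symmetric groups and tilting modules via affine matrix-ball construction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We determine the left, right, and two-sided $p$-cells of the extended affine symmetric group, in every rank and for every prime $p$. They are computed by iterating the affine matrix-ball construction (AMBC). The main step concerns the intersection of a left and a right Kazhdan--Lusztig cell: there, AMBC identifies the coefficients of the $p$-canonical basis with Weyl multiplicities of tilting modules for a product of general linear groups. As an application, we decide when two indecomposable tilting modules of $GL_n$ generate the same thick tensor ideal, including the case $p\leq n$.
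\end{abstract}

\setcounter{tocdepth}{1}
\maketitle
\tableofcontents

\section{Introduction}
The Kazhdan--Lusztig cells of the symmetric group can be read from the Robinson--Schensted correspondence \cite{KL79}. Shi \cite{Shi86} and Lusztig \cite{Lus85} obtained a similar description for the affine symmetric group, with tabloids in place of tableaux. The affine matrix-ball construction (AMBC) of \cite{CPY18,CLP} completes their description to a bijection, which attaches two tabloids $P(w),Q(w)$ of a common shape $\lambda$ and an integer vector to each extended affine permutation $w$.

Kim and Pylyavskyy \cite{KP}, building on work of Xi \cite{Xi02}, explained the meaning of this vector. After normalization it is a dominant weight $\sigma(w)$ of $F_\lambda=\prod_i GL_{m_i}$, where $m_i$ is the multiplicity of $i$ in $\lambda$, and it governs multiplication in the asymptotic Hecke algebra. Their key observation is that star operations and the shift change $\sigma(w)$ only by characters of $F_\lambda$. A statement proved in one convenient part of a two-sided cell can therefore be carried to the whole cell.

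In characteristic $p$, the Kazhdan--Lusztig basis $\{b_w\}$ is replaced by the $p$-canonical basis $\{\pb_w\}$ of \cite{JMW14,JW17}, and cells are replaced by $p$-cells. Jensen \cite{Jen20} proved that the $p$-cells of the finite symmetric group are the ordinary cells. The affine case is different: there are infinitely many $p$-cells already in type $\tilde A_1$. To our knowledge, they have not been determined in type $\tilde A_{n-1}$ for general $n$ and any prime.

Earlier work concentrates on the antispherical $p$-cells, which are related to tensor ideals of tilting modules. This relation goes back to Ostrik \cite{Ost97} for quantum groups, and Andersen \cite{And04} studied its modular version. For $p$ larger than the Coxeter number, Achar, Hardesty, and Riche \cite{AHR} proposed a recursive picture in which the antispherical $p$-cells inside an ordinary cell are controlled by tilting modules of a reductive centralizer. Achar and Hardesty \cite{AH24} established the connection with tilting bundles on nilpotent orbits in the same range. For $GL_n$ and arbitrary $p$, the negligible tilting modules were determined in \cite{BEEO20}.

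We apply the method of \cite{KP} to the $p$-canonical basis. This gives a recursion of the kind predicted in \cite{AHR}, but for all $p$-cells of affine type $A$ and all primes. Write $\Delta(\sigma)$ and $\Til(\sigma)$ for the Weyl module and the indecomposable tilting module of $F_\lambda$ with highest weight $\sigma$.

\begin{thm*}[Theorem \ref{thm:coeff}]
If $P(y)=P(w)$ and $Q(y)=Q(w)$, then the coefficient of $b_y$ in $\pb_w$ is the multiplicity $(\Til(\sigma(w)):\Delta(\sigma(y)))$.
\end{thm*}

Write $\sigma\approx\tau$ if $\Til(\sigma)$ and $\Til(\tau)$ generate the same thick tensor ideal of tilting modules.

\begin{thm*}[Theorem \ref{thm:cells}]
Two elements $x,y$ lie in the same two-sided $p$-cell if and only if they have the same shape and $\sigma(x)\approx\sigma(y)$. They lie in the same left (resp.\ right) $p$-cell if and only if, in addition, $Q(x)=Q(y)$ (resp.\ $P(x)=P(y)$).
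\end{thm*}

The relation $\approx$ is again computed by AMBC. Division by $p$ turns a dominant weight $\kappa$ of $GL_m$ into an affine permutation $x_\kappa$ of period $m$. Apply this to each component of $\sigma(w)$, run AMBC on the results, and repeat. The shapes that appear form a finite rooted tree $\tree(w)$. Its computation requires no knowledge of tilting characters.

\begin{thm*}[Theorem \ref{thm:tree}]
The two-sided $p$-cells are the fibers of $w\mapsto\tree(w)$, and the left $p$-cells are the fibers of $w\mapsto(Q(w),\tree(w))$. Two tilting modules $\Til(\kappa),\Til(\nu)$ of $GL_n$ generate the same thick tensor ideal if and only if $\tree(x_\kappa)=\tree(x_\nu)$.
\end{thm*}

We also list the trees that occur. We do not determine the partial order between $p$-cells of different shapes.

Section 2 collects the results that we quote. Section 3 transports the $p$-canonical basis along star operations and the shift. In Section 4 we state the first theorem and treat rectangular shapes by a Fourier transform for the cyclic quiver, and in Section 5 we reduce the general case to rectangles. Section 6 describes the $p$-cells, and Section 7 deals with tensor ideals and trees. The appendix concerns the non-extended group.

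\section{Backgrounds}
\subsection{Setup}
Fix an algebraically closed field $\Bbbk$ of characteristic $p>0$. Let $W=W_n$ be the group of bijections $w\colon\bZ\to\bZ$ with $w(a+n)=w(a)+n$, written as windows $[w(1),\dots,w(n)]$. It contains the symmetric group $\Sym_n$, the shift $\omega\colon a\mapsto a+1$, and, for $n\geq2$, the simple reflections $s_i$ with $i\in\bZ/n$. The left and right descent sets are $L(w),R(w)\subset\bZ/n$.

For $a\in[1,n]$ put $c_a(w)=\ceil{w(a)/n}-1$, and let $\deg w=\sum_a c_a(w)$. Up to translation, the number of inversions of $w$ between two distinct residue classes $a,b$ is
\[
\inv_w(a,b)=\left|\floor{\frac{w(a)-w(b)}{n}}-\floor{\frac{a-b}{n}}\right|,
\]
and $\ell(w)=\sum_{1\leq a<b\leq n}\inv_w(a,b)$. The Bruhat order induces the dominance order on $\Sym_n\backslash W/\Sym_n$. Thus
\begin{equation}\label{eq:dominance}
y\leq w\ \Longrightarrow\ \deg y=\deg w\ \text{ and }\ \max_{|A|=k}\sum_{a\in A}c_a(y)\leq\max_{|A|=k}\sum_{a\in A}c_a(w)\ \text{ for all }k.
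\end{equation}

For $\lambda=(1^{m_1}2^{m_2}\cdots)\vdash n$, let $\lambda'$ be its transpose and let $F_\lambda=\prod_iGL_{m_i}(\Bbbk)$. We identify the set $\Dom(F_\lambda)$ of dominant weights with the set of $\sigma\in\bZ^{l(\lambda)}$ such that $\sigma_a\geq\sigma_{a+1}$ whenever $\lambda_a=\lambda_{a+1}$. The entries with $\lambda_a=i$ form $\sigma^{(i)}\in\Dom(GL_{m_i})$. The sum of the entries of $\sigma$ is $|\sigma|$. As in \cite{KP}, a weight is \emph{determinantal} if each $\sigma^{(i)}$ is constant.

Write $\tau\preceq\sigma$ if $\Til(\tau)$ is a summand of $\Til(\sigma)\otimes \Til$ for some tilting module $\Til$. This is a preorder, and $\approx$ is the associated equivalence. Since $\Til(\sigma)=\boxtimes_i\Til(\sigma^{(i)})$, both relations can be tested componentwise. If $\xi$ is determinantal, then $\sigma+\xi\approx\sigma$ and $(\Til(\sigma+\xi):\Delta(\tau+\xi))=(\Til(\sigma):\Delta(\tau))$.

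\subsection{The $p$-canonical basis}
Let $\cH$ be the Hecke algebra of $W$ over $\bZ[v^{\pm1}]$, with Kazhdan--Lusztig basis $\{b_w\}$ normalized so that $b_s$ specializes to $1+s$ at $v=1$. Let $\Fl=\Fl_n$ be the complex affine flag variety of $GL_n$, with Schubert cells $C_w$, their closures $X_w$, and opposite cells $C^w$. On $X_w$ we have the intersection complex $\IC_w$ over $\bQ$ and the indecomposable parity sheaf $\cE_w$ over $\Bbbk$ \cite{JMW14}. The latter is a summand of the direct image of the shifted constant sheaf on a Bott--Samelson resolution.

For a complex $\cE$, let $\chi(\cE)$ be the function $z\mapsto\sum_i\dim H^{-i}(\cE_z)v^i$. The $p$-canonical basis is defined by
\[
\chi(\cE_w)=\sum_y d_{y,w}\,\chi(\IC_y),\qquad \pb_w=\sum_y d_{y,w}\,b_y.
\]
We use the following properties \cite[Proposition 4.2]{JW17}.
\begin{enumerate}[label=(B\arabic*)]
\item The $d_{y,w}$ lie in $\bN[v^{\pm1}]$ and are invariant under $v\mapsto v^{-1}$. Moreover $d_{w,w}=1$, and $d_{y,w}=0$ unless $y\leq w$, $L(y)\supset L(w)$, and $R(y)\supset R(w)$.
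\item The structure constants of $\{\pb_w\}$ lie in $\bN[v^{\pm1}]$.
\item $d_{y,w}=d_{y^{-1},w^{-1}}=d_{\omega y,\omega w}=d_{y\omega,w\omega}$.
\end{enumerate}
Write $x\leq_L y$ if $\pb_x$ occurs in $\pb_u\,\pb_y$ for some $u$, and define $\leq_R$ and $\leq_{LR}$ similarly. These are preorders by (B2). The classes of the associated equivalences $\sim_L,\sim_R,\sim_{LR}$ are the \emph{$p$-cells}. Throughout, these symbols refer to the $p$-canonical basis.

By (B1), the left ideal $\cH b_{s_i}$ has the two bases $\{b_y\mid i\in R(y)\}$ and $\{\pb_y\mid i\in R(y)\}$. In particular, $x\leq_Ly$ implies $R(x)\supset R(y)$.

\subsection{AMBC and Kazhdan--Lusztig cells}
A \emph{tabloid} of shape $\lambda$ is a division of $\bZ/n$ into rows of sizes $\lambda_1,\lambda_2,\dots$. Its descent set $\Des(T)$ consists of those $i$ that lie in a strictly higher row than $i+1$. A \emph{stream} of $w$ is the restriction of $w$ to a set $A+n\bZ$, with $A\subset[1,n]$, on which $w$ is increasing. Its \emph{density} is $|A|$ and its \emph{altitude} is $\sum_{a\in A}c_a(w)$. On a stream of density $i$ and altitude $e$, each $c_a(w)$ equals $\floor{e/i}$ or $\ceil{e/i}$.

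AMBC sends $w$ to a triple $(P(w),Q(w),\rho(w))$ \cite{CPY18}. The common shape $\lambda$ of the two tabloids is the \emph{shape} of $w$. Subtract from $\rho(w)$ the offset vector of \cite[\S2.2]{KP}, which depends only on $P(w)$ and $Q(w)$, and then reverse the entries belonging to each group of equal parts of $\lambda$. Call the result $\sigma(w)$. Then $w\mapsto(P(w),Q(w),\sigma(w))$ is a bijection from $W$ onto the set of triples consisting of two tabloids of some shape $\lambda\vdash n$ and an element of $\Dom(F_\lambda)$.

Suppose $n\geq3$ and exactly one of $i,i+1$ lies in $R(w)$. Then exactly one of $ws_i,ws_{i+1}$ has the same property. It is denoted $w^*$, and $w\mapsto w^*$ is the right star operation for $\{i,i+1\}$. A \emph{right move} is a right star operation or a map $w\mapsto w\omega^{\pm1}$. Left moves are defined symmetrically.

Given $\lambda$, cut $\bZ$ into consecutive intervals $B_j$ ($j\in\bZ$), called \emph{blocks}, such that $B_1$ starts at $1$, $|B_j|=\lambda'_j$ for $j\in[1,\lambda_1]$, and $B_{j+\lambda_1}=B_j+n$. Let $I$ be the set of residues $i$ such that $i$ and $i+1$ lie in one block. Let $W_I$ be the corresponding Young subgroup, with longest element $w_I$. The \emph{anti-canonical} tabloid $\Ta_\lambda$ has $B_j$, in increasing order, as its $j$-th column. It is the only tabloid of shape $\lambda$ whose descent set contains $I$, because there is only one $0$--$1$ matrix with row sums $\lambda$ and column sums $\lambda'$. We write $w_\lambda(\sigma)$ for the element with coordinates $(\Ta_\lambda,\Ta_\lambda,\sigma)$.

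The following is all that we need about AMBC.
\begin{enumerate}[label=(A\arabic*)]
\item We have $L(w)=\Des(P(w))$ and $R(w)=\Des(Q(w))$, and $\lambda_1$ is the largest density of a stream of $w$. The elements of shape $\lambda$ form a two-sided Kazhdan--Lusztig cell $\tsc_\lambda$, which contains $w_I$. Exactly one tabloid $\Tc_\lambda$ of shape $\lambda$ has no descent in $[1,n-1]$. See \cite[\S\S2--3]{KP}.
\item A right move preserves $P$. Its effect on $Q$ depends only on $Q$, and it adds to $\sigma$ a determinantal vector depending only on $Q$ and the move. Any two tabloids of the same shape are connected by such moves. The same holds for left moves with $P$ and $Q$ exchanged. See \cite[Propositions 5.5 and 5.10, Lemma 6.2]{KP}.
\item A left star operation for $\{i,i+1\}\subset[1,n-1]$ preserves $\rho$. If $P$ is a standard Young tableau, it acts on $P$ by the usual dual Knuth move. The move $w\mapsto\omega w$ adds $1$ to each entry of $P$, and adds $1$ to the coordinate of $\rho$ indexed by the row of $P(w)$ containing $n$. See \cite[Theorem 3.11]{CLP} and the proof of \cite[Proposition 5.5]{KP}.
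\item The element $w_\lambda(\sigma)$ is a disjoint union of streams of densities $\lambda_a$ and altitudes $\sigma_a$. In the asymptotic Hecke algebra, the basis elements indexed by the $w_\lambda(\sigma)$ multiply as the characters of the $\Delta(\sigma)$. See \cite[Theorems 5.1.12 and 8.2.1]{Xi02} and \cite[Theorem 4.2]{KP}.
\end{enumerate}

\begin{lem}\label{lem:anti}
The element $w_\lambda(\sigma)$ is the only $w\in W$ such that $w$ and $w^{-1}$ decrease on each block and $w$ is a disjoint union of streams of densities $\lambda_a$ and altitudes $\sigma_a$. In such a union, a stream of density $i$ has one position and one value in each of $B_1,\dots,B_i$.
\end{lem}
\begin{proof}
By (A1) and (A4), $w_\lambda(\sigma)$ has these properties. For any such $w$, a stream has at most one position and one value in each block. The last assertion follows from the uniqueness of the $0$--$1$ matrix above. Being increasing, the $a$-th stream sends the $t$-th of the blocks that it meets to the $(t+\sigma_a)$-th. Hence $\sigma$ determines all the numbers $|w(B_j)\cap B_k|$, and so determines $W_IwW_I$. Finally, $w$ is the longest element of this double coset.
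\end{proof}

\subsection{Comparing parity sheaves}\label{sec:minimal}
Consider a variety with a stratification by smooth connected strata. Let $\cE$ be a complex which, together with its dual, is constructible for this stratification. Suppose that $\cE$ is supported on the closure of a stratum $S_0$, where it restricts to the constant sheaf shifted by $\dim S_0$. Call $\cE$ \emph{minimal} if, for every other stratum $S$, the natural map $i_S^!\cE\to i_S^*\cE$ is zero on cohomology sheaves. This property passes to external products. Up to shift, it also passes to smooth pullbacks and descends along smooth surjections.

A minimal complex is indecomposable. Indeed, for a nonzero summand vanishing on $S_0$, the map above is generically an isomorphism along a stratum of maximal dimension in its support. Conversely, indecomposable parity sheaves extending constant sheaves are minimal in the settings used here, where all the local systems involved are constant. A nonzero map would split off a shifted constant sheaf on $S$ over an open union of strata in which $S$ is closed, contradicting \cite[Proposition 2.11]{JMW14}.

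We also use the following theorem of McNamara \cite{McN} and Hone--Williamson \cite{HW}. For a resolution of an irreducible variety, the direct image of the constant sheaf has a unique indecomposable summand with full support, and this summand does not depend on the resolution. It is called the \emph{geometric extension}.

\section{Shift, Knuth moves, and the $p$-canonical basis}
In this section we show that the transport argument of \cite{KP} applies to the coefficients $d_{y,w}$. For star operations the next lemma is due to Jensen \cite[\S4]{Jen20}. We include a short proof.

\begin{lem}\label{lem:move}
Suppose that $R(x)=R(y)$, and that a right move sends $x,y$ to $x',y'$. Then $x'\sim_Rx$ and $d_{x,y}=d_{x',y'}$. Moreover, $x\leq_Ly$ if and only if $x'\leq_Ly'$. The symmetric statements hold for left moves.
\end{lem}
\begin{proof}
By (B3) we need only treat a right star operation. Let $s,t$ be the two reflections involved. Let $D_s$ be the set of elements having $s$ but not $t$ as a right descent, and define $D_t$ likewise. The left module $V_s=\cH b_s/(\cH b_s\cap\cH b_t)$ has the bases $\{b_u\}_{u\in D_s}$ and $\{\pb_u\}_{u\in D_s}$.

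For $u\in D_s$ we have $b_ub_t=b_{ut}+\sum_{z<u,\,zt<z}\mu(z,u)b_z$. A term with $zs>z$ can be nonzero only if $z=us$ \cite[(2.3.f)]{KL79}. Hence right multiplication by $b_t$ gives an isomorphism of left modules $\theta\colon V_s\to V_t$ with $\theta(b_u)=b_{u^*}$. Its inverse is right multiplication by $b_s$.

By (B2), both $\theta$ and $\theta^{-1}$ have nonnegative matrices in the $p$-canonical bases, so these matrices are monomial. Self-duality gives $\theta(\pb_u)=\pb_{u^\dagger}$ for some bijection $u\mapsto u^\dagger$ from $D_s$ to $D_t$. Thus $d_{z,u}=d_{z^*,u^\dagger}$ for $z,u\in D_s$. It follows that $u^*\leq u^\dagger$ and $(u^\dagger)^*\leq u$. Therefore $u$ and $u^\dagger$ lie in the same coset $g\langle s,t\rangle$, where we take $g$ minimal. If $u=gs$, then $gst\leq u^\dagger$ forces $u^\dagger=gst=u^*$. Bijectivity then gives $(gts)^\dagger=gt=(gts)^*$. So $\theta(\pb_u)=\pb_{u^*}$ for all $u\in D_s$, and all three assertions follow.
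\end{proof}

For $\tau,\sigma\in\Dom(F_\lambda)$ put $d_\lambda(\tau,\sigma)=d_{w_\lambda(\tau),w_\lambda(\sigma)}$.

\begin{prop}\label{prop:transport}
For every determinantal $\xi$ we have $d_\lambda(\tau+\xi,\sigma+\xi)=d_\lambda(\tau,\sigma)$. If $y,w\in\tsc_\lambda$ satisfy $P(y)=P(w)$ and $Q(y)=Q(w)$, then $d_{y,w}=d_\lambda(\sigma(y),\sigma(w))$.
\end{prop}
\begin{proof}
We use a loop of the kind studied in \cite{CLP}. Let $k$ be a column length of $\lambda$. Choose a standard Young tableau $T$ of shape $\lambda$ in which $n-k+1,\dots,n$ lie in rows $1,\dots,k$, respectively. Adding $k$ to each entry modulo $n$ and sorting the rows gives another standard tableau $T'$, with $1,\dots,k$ in rows $1,\dots,k$.

Any two standard tableaux of the same shape are connected by dual Knuth moves. So we can go from $\Ta_\lambda$ to $T$ by left star operations, then to $T'$ by $\omega^k$, and back to $\Ta_\lambda$ by left star operations. By (A3), this sequence sends $w_\lambda(\sigma)$ to $w_\lambda(\sigma+(1^k,0,\dots,0))$ for every $\sigma$. The vectors $(1^k,0,\dots,0)$ generate the group of determinantal vectors, so Lemma \ref{lem:move} proves the first assertion.

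For the second, use (A2) to bring both tabloids of $y$ and $w$ to $\Ta_\lambda$ by one sequence of moves. This preserves $d_{y,w}$ and adds the same determinantal vector to $\sigma(y)$ and $\sigma(w)$.
\end{proof}

\section{Tilting characters and AMBC}
Our first main result identifies the coefficients considered above.

\begin{thm}\label{thm:coeff}
If $y,w\in W$ satisfy $P(y)=P(w)$ and $Q(y)=Q(w)$, then
\[
d_{y,w}=(\Til(\sigma(w)):\Delta(\sigma(y))).
\]
\end{thm}

In this section we prove it for $\lambda=(r^m)$. The case $r=1$ amounts to the relation between parity sheaves and tilting modules in \cite{JMW16}; see also \cite{Mau14}. Fourier transforms for affine quivers were used in characteristic zero by Lusztig \cite{Lus92}. A related occurrence of Schur algebras is the imaginary Schur--Weyl duality of \cite{KM17}.

Fix $r,N\geq1$. Let $V$ be the space of representations $x=(x_j)_{j\in\bZ/r}$ of the cyclic quiver with arrows $j\to j-1$ and the space $\bC^N$ at each vertex. Let $\cN\subset V$ be the nilpotent locus, and put $G=GL_N(\bC)^r$. A nilpotent representation is a direct sum of uniserial ones, called \emph{segments}, each determined by its length and the vertex of its socle. The stabilizer of a point of $\cN$ is an extension of a product of general linear groups by a unipotent group. Hence the theory of $G$-equivariant parity sheaves \cite[\S2]{JMW14} applies over any field, and all equivariant local systems on orbits are constant.

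For $\sigma\vdash N$, let $M_\sigma$ have one segment of length $\sigma_a$ with socle at $j$, for each part $\sigma_a$ and each vertex $j$. We call these representations \emph{periodic}.

Let $\ba=(\ba^1,\ba^2,\dots)$ be a sequence of dimension vectors with sum $(N,\dots,N)$. Let $Z_\ba$ be the variety of pairs $(K_\bullet,x)$, where $K_\bullet$ is a graded flag with $\dim K_i/K_{i-1}=\ba^i$ and $xK_i\subset K_{i-1}$. It is a vector bundle over a product of flag varieties. Let $\cL_\ba$ be the direct image on $\cN$ of its constant sheaf, shifted by $\dim Z_\ba$.

For a nilpotent representation $M$, let $\ba(M)$ be the type of the flag $(\ker x^i)_i$. Its $i$-th term counts the segments of length at least $i$ according to their socles. So $\ba(M)$ determines $M$, and $M$ is periodic exactly when all terms of $\ba(M)$ are constant vectors. For $\alpha\vdash N$ write $\cL_\alpha$ for $\cL_\ba$ with $\ba^i=(\alpha_i,\dots,\alpha_i)$. Thus $\cL_{\ba(M_\sigma)}=\cL_{\sigma'}$.

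In the next two lemmas the coefficient field may be either $\Bbbk$ or $\bQ$.

\begin{lem}\label{lem:monomial}
Each $\cL_\ba$ is a parity complex, and $\chi(\cL_\ba)$ does not depend on the coefficient field. The parity sheaf $\cE(M)$ of the orbit of $M$ exists and occurs once in $\cL_{\ba(M)}$. All other summands belong to orbits in the boundary of the orbit of $M$.
\end{lem}
\begin{proof}
We follow Spaltenstein's paving argument. Project the fiber of $Z_\ba$ over a representation $M$ to the variety of graded subspaces $K_1$ of its socle. The group $\operatorname{Aut}(M)$ acts on the socle through a product of parabolic subgroups. So this variety is paved by orbits of a unipotent subgroup of $\operatorname{Aut}(M)$. Over each orbit the projection is trivial, and its fiber is a variety of the same kind for $M/K_1$. By induction the fiber over $M$ has an affine paving. This proves the first sentence.

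In the irreducible variety $Z_{\ba(M)}$, the condition that $x\colon K_{i+1}/K_i\to K_i/K_{i-1}$ be injective for all $i\geq1$ is open. It says that $K_i=\ker x^i$, so it defines a copy of the orbit of $M$. Thus $Z_{\ba(M)}$ resolves the closure of this orbit, and the rest follows.
\end{proof}

Let $\Pi^\alpha$ be the permutation module of $\Sym_N$ on $\Sym_N/\Sym_\alpha$. The indecomposable summands of these modules are the Young modules $Y^\beta$, one for each $\beta\vdash N$. The module $Y^\beta$ occurs in $\Pi^\alpha$ only if $\beta\trianglerighteq\alpha$ \cite{Jam83}. Over $\bQ$ the Young modules are the Specht modules.

\begin{lem}\label{lem:fourier}
Let $\sigma,\alpha\vdash N$.
\begin{enumerate}[label=\textup{(\arabic*)}]
\item If $M$ is not periodic, then no shift of $\cE(M_\sigma)$ occurs in $\cL_{\ba(M)}$.
\item The multiplicity of $\cE(M_\sigma)[i]$ in $\cL_\alpha$ is zero for $i\neq0$. For $i=0$ it is the multiplicity of $Y^{\sigma'}$ in $\Pi^\alpha$.
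\end{enumerate}
\end{lem}
\begin{proof}
We forget equivariance; the $\cE(M)$ remain indecomposable because they are minimal. The trace pairing identifies $V^*$ with the representations $y=(y_j)$ of the opposite quiver. The annihilator of the bundle $Z_\ba$ is
\[
\widehat Z_\ba=\{(K_\bullet,y)\mid yK_i\subset K_i\text{ for all }i\}.
\]
The Fourier--Sato transform is an equivalence on conic complexes. With the usual normalization, it takes $\cL_\ba$ to the direct image of the constant sheaf on $\widehat Z_\ba$, shifted by $\dim\widehat Z_\ba$ \cite[\S3.7]{KS90}. Let $U\subset V^*$ be the open set where every $y_j$ is invertible and their product around the cycle has distinct eigenvalues. Let $\Psi$ be the Fourier transform followed by restriction to $U$.

For $y\in U$, every $y$-stable graded subspace has constant dimension vector. Hence
\begin{equation}\label{eq:vanish}
\Psi(\cL_{\ba(M)})=0\quad\text{and}\quad\Psi(\cE(M))=0\qquad\text{if $M$ is not periodic.}
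\end{equation}
A $y$-stable flag of type $\alpha$ is an ordered partition of the $N$ eigenvalues into sets of sizes $\alpha_i$. Put $D=\dim V=\dim\widehat Z_\alpha$. The monodromy of the eigenvalues over $U$ is all of $\Sym_N$, and $\Psi(\cL_\alpha)$ is the local system $\Pi^\alpha$ placed in degree $-D$.

We claim that $\Hom(\cL_\alpha,\cL_\beta)\to\Hom_{\Sym_N}(\Pi^\alpha,\Pi^\beta)$ is surjective. After Fourier transform, this map is the restriction in Borel--Moore homology
\[
H^{BM}_{2D}(\widehat Z_\alpha\times_{V^*}\widehat Z_\beta)\longrightarrow H^{BM}_{2D}\bigl((\widehat Z_\alpha\times_{V^*}\widehat Z_\beta)|_U\bigr);
\]
see \cite[\S8.6]{CG97}. The variety on the right is a finite covering of $U$. Its top homology is spanned by the classes of its components, and the classes of their closures lift them. This proves the claim.

Thus $\Psi$ is full on the summands of $\cL=\bigoplus_\alpha\cL_\alpha$. An indecomposable summand has a local endomorphism ring, so its image is zero or a Young module in degree $-D$. Two indecomposable summands with the same nonzero image are isomorphic, since mutually inverse isomorphisms lift to maps whose composites are not nilpotent. Every Young module is such an image.

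Suppose that $\cE(M)[i]$ occurs in $\cL$ and has nonzero image. Then $M$ is periodic by \eqref{eq:vanish}. By Verdier duality $\cE(M)[-i]$ also occurs, and both images lie in degree $-D$, so $i=0$. There are as many Young modules as periodic representations. Hence $\Psi(\cE(M_\sigma))=Y^{\beta(\sigma)}[D]$ for a permutation $\sigma\mapsto\beta(\sigma)$ of the partitions of $N$. As $\cE(M_\sigma)$ occurs in $\cL_{\sigma'}$, we have $\beta(\sigma)\trianglerighteq\sigma'$ for all $\sigma$. On a finite poset this forces $\beta(\sigma)=\sigma'$. This proves (2), and (1) follows from \eqref{eq:vanish}.
\end{proof}

\begin{prop}\label{prop:rect}
If $\lambda=(r^m)$, then $d_\lambda(\tau,\sigma)=(\Til(\sigma):\Delta(\tau))$ for all $\tau,\sigma\in\Dom(GL_m)$.
\end{prop}
\begin{proof}
Both sides vanish unless $|\tau|=|\sigma|$. By Proposition \ref{prop:transport} we may assume that $\tau$ and $\sigma$ are partitions of some $N\geq1$. On $\cN$ write
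\begin{equation}\label{eq:quiver}
\chi(\cE_\Bbbk(M))=\sum_{M'}d_{M',M}\,\chi(\cE_\bQ(M')).
\end{equation}

We first compute $d_{M_\tau,M_\sigma}$. By Lemma \ref{lem:monomial}, the functions $\chi(\cL_{\ba(M)})$ form a basis of a $\bZ[v^{\pm1}]$-module, and so do the $\chi(\cE(M))$ for either field. By Lemma \ref{lem:fourier}(1), the members with non-periodic $M$ span the same submodule in all three bases. Identify the quotient with the symmetric functions of degree $N$ by sending $\chi(\cL_\alpha)$ to the elementary symmetric function $e_\alpha$.

We use two results of Donkin \cite[\S\S1 and 3]{Don93}. For $GL_h$ with $h\geq N$, the multiplicity of $\Til(\sigma)$ in the tilting module $\bigotimes_i\Lambda^{\alpha_i}\Bbbk^h$ is that of $Y^{\sigma'}$ in $\Pi^\alpha$. Also, $(\Til(\sigma):\Delta(\tau))$ does not depend on $h$ as long as $\sigma$ and $\tau$ have at most $h$ parts. By Lemma \ref{lem:fourier}(2) and the first result, $\chi(\cE_\Bbbk(M_\sigma))$ maps to the character of $\Til(\sigma)$. Likewise $\chi(\cE_\bQ(M_\sigma))$ maps to the Schur function $s_\sigma$. Therefore $d_{M_\tau,M_\sigma}=(\Til(\sigma):\Delta(\tau))$.

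We now pass to $\Fl$ by Lusztig's correspondence \cite[\S11]{Lus90}. Let $(e_a)_{a\in\bZ}$ be a topological basis of $\bC((t))^n$ with $te_a=e_{a+n}$. Let $\Lambda_j$ be the lattice spanned by the $e_a$ with $a\geq\min B_j$. Let $X$ be the variety of lattice chains $\Lambda'_j\supset\Lambda'_{j+1}$ such that $\Lambda'_{j+r}=t\Lambda'_j$ and $\Lambda'_j\subset\Lambda_j$ has codimension $N$. It is closed in a partial affine flag variety.

The chain $\Lambda_\bullet$ is a completed projective representation of the cyclic quiver, with $m$ generators at each vertex, and $X$ parametrizes its quotients of dimension $(N,\dots,N)$. By uniqueness of projective covers, two quotients are isomorphic exactly when they lie in one orbit of the parahoric subgroup $\operatorname{Aut}(\Lambda_\bullet)$. Choosing bases of the quotient gives a $G$-torsor over $X$. Recording the images of the generators identifies this torsor with an open subset of $\cN\times(\bC^N)^{n}$.

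Pull $\cE(M)$ back to this open set, descend it to $X$, and pull the result back to $\Fl$. If $M$ is not a quotient of $\Lambda_\bullet$, we get zero. Otherwise, up to a shift independent of $M$, we get a minimal parity complex. By Section \ref{sec:minimal} it is $\cE_w$ (or $\IC_w$, over $\bQ$), where $w$ is the longest element of the double coset belonging to $M$.

By Lemma \ref{lem:anti}, the $a$-th stream of $w_\lambda(\sigma)$ sends a position in $B_j$ to a value in $B_{j+\sigma_a}$ for every $j$. It thus contributes one segment of length $\sigma_a$ at each vertex to $\Lambda_\bullet/w_\lambda(\sigma)\Lambda_\bullet$. So $w_\lambda(\sigma)$ belongs to $M_\sigma$, and \eqref{eq:quiver} gives $d_\lambda(\tau,\sigma)=d_{M_\tau,M_\sigma}$.
\end{proof}

\begin{example}
Let $r=4$ and $N=m=2$. The orbit of $M_{(1,1)}$ is the origin. The orbit closure of $M_{(2)}$ consists of four $2\times2$ matrices of rank at most one whose cyclically consecutive products vanish. This is the singularity of Kashiwara and Saito \cite{KS97}. The proposition gives $d_{(4,4)}((1,1),(2,0))=1$ for $p=2$ and $0$ for odd $p$, since $\Bbbk^2\otimes\Bbbk^2$ is indecomposable only for $p=2$.
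\end{example}

\section{Proof of Theorem \ref{thm:coeff}}
Proposition \ref{prop:transport} lets us move streams of different densities far away from each other. We show that they then no longer interact.

Let $[1,n]=A_1\sqcup\dots\sqcup A_k=A'_1\sqcup\dots\sqcup A'_k$ with $|A_i|=|A'_i|=n_i$. Let $\mathcal Y$ be the set of $u\in W$ that map $A_i+n\bZ$ onto $A_i'+n\bZ$ for all $i$. Identify these two sets with $\bZ$ by the increasing bijections that take $A_i$ and $A_i'$ to $[1,n_i]$. This gives a bijection $u\mapsto(u_1,\dots,u_k)$ from $\mathcal Y$ to $\prod_iW_{n_i}$, which preserves the numbers $c_a$. Call $u\in\mathcal Y$ \emph{separated} if $c_a(u)>c_b(u)$ whenever $a\in A_i$, $b\in A_j$, and $i<j$.

The next lemma is an affine instance of the interval pattern method of Woo and Yong \cite{WY08}, which was applied to parity sheaves in \cite{LM21}.

\begin{lem}\label{lem:levi}
Let $y,w\in\mathcal Y$. If $w$ is separated and $\deg y_i=\deg w_i$ for all $i$, then $d_{y,w}=\prod_id_{y_i,w_i}$.
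\end{lem}
\begin{proof}
For separated $u$, write $u(a)=\bar u(a)+nc_a(u)$. If $a\in A_i$, $b\in A_j$, and $i<j$, then
\[
\inv_u(a,b)=c_a(u)-c_b(u)+\floor{\frac{\bar u(a)-\bar u(b)}n}-\floor{\frac{a-b}n},
\]
because the right side is nonnegative. The sum over $A_i\times A_j$ is $n_j\deg u_i-n_i\deg u_j$ plus a term depending only on $A_i,A_j,A'_i,A'_j$. Thus $\ell(u)-\sum_i\ell(u_i)$ depends only on the degrees of the $u_i$.

Let $z\in\mathcal Y$ be the element for which $z_i$ has length zero and degree $\deg w_i$. For $a\in A_i$, the number $c_a(z)$ is the floor or ceiling of the average of the $c_b(w)$ over $b\in A_i$. So $z$ is separated, and
\begin{equation}\label{eq:length}
\ell(w)-\ell(z)=\sum_i\ell(w_i).
\end{equation}

Put $\Omega=X_w\cap C^z$. Recall that there is a unipotent subgroup $U_z$ of the Iwahori subgroup, of dimension $\ell(z)$, such that the action map $U_z\times\Omega\to X_w$ is an open embedding \cite[\S7.3]{Kum02}. Hence $\Omega$ is irreducible of dimension $\ell(w)-\ell(z)$. It meets $C_u$ exactly when $z\leq u\leq w$. Similarly, $\Omega'=\prod_i(X_{w_i}\cap C^{z_i})$ is open in $\prod_iX_{w_i}$ and meets each of its cells.

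There is a closed embedding $\iota\colon\prod_i\Fl_{n_i}\to\Fl$. It places the $i$-th flag in the span of the $e_a$ with $a\in A_i'+n\bZ$, and forms the direct sum in which the $i$-th flag takes its steps at the indices in $A_i+n\bZ$. The map $\iota$ sends the torus-fixed point $(u_i)_i$ to $u$. It is equivariant for the block diagonal loop group, whose Iwahori and opposite Iwahori subgroups lie in those of $GL_n$. So it maps $\prod_iC_{u_i}$ into $C_u$ and $\prod_iC^{u_i}$ into $C^u$.

It follows that $\iota(\Omega')$ is closed in $\Omega$, and \eqref{eq:length} gives $\iota(\Omega')=\Omega$. The two stratifications agree. In particular, the Bruhat interval $[z,w]$ consists of those $u\in\mathcal Y$ with $u_i\leq w_i$ for all $i$.

Let $u\in[z,w]$. Both $\cE_u$ and a Bott--Samelson resolution of $X_u$ are $U_z$-equivariant. By the product decomposition above, $\cE_u|_\Omega[-\ell(z)]$ is minimal and is a summand of the direct image from a resolution of its support. The same is true of $(\boxtimes_i\cE_{u_i})|_{\Omega'}$. Both are therefore the geometric extension, shifted by the dimension of the support, and so they are isomorphic. This also holds over $\bQ$.

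The functions $\chi(\IC_u)|_\Omega$ for $u\in[z,w]$ are linearly independent, and they vanish for the other $u\leq w$. Restricting the defining equations of the coefficients to $\Omega$ and $\Omega'$ now proves the lemma for $y\in[z,w]$. Finally, $z_i\leq y_i$ for all $i$, so $z\leq y$. If $y\notin[z,w]$, then $y\not\leq w$ and some $y_i\not\leq w_i$, so both sides vanish.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:coeff}]
By Proposition \ref{prop:transport} we must show that $d_\lambda(\tau,\sigma)=(\Til(\sigma):\Delta(\tau))$, and we may add any determinantal vector to both weights.

List the distinct parts of $\lambda$ in any order as $r_1,\dots,r_k$. Decompose $w=w_\lambda(\sigma)$ and $y=w_\lambda(\tau)$ into streams as in Lemma \ref{lem:anti}. Choose the determinantal vector so that, for both elements, every $c_a$ on a stream of density $r_i$ exceeds every $c_b$ on a stream of density $r_j$ whenever $i<j$.

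Let $A_i$ and $A_i'$ be the positions and values in $[1,n]$ of the streams of $w$ of density $r_i$. Each of these sets has $m_{r_i}$ elements in each of $B_1,\dots,B_{r_i}$. Since $w$ decreases on a block, the sets $A_i$ that meet it occupy consecutive intervals, in order of increasing $i$. Since $w^{-1}$ decreases on it, the sets $A'_i$ do so in order of decreasing $i$. So these sets do not depend on $\sigma$, and $w$ and $y$ are separated elements of the same set $\mathcal Y$. By Lemma \ref{lem:anti}, $w_i$ and $y_i$ are the anti-canonical elements for the rectangle $(r_i^{m_{r_i}})$ with weights $\sigma^{(r_i)}$ and $\tau^{(r_i)}$.

If $|\sigma^{(r_i)}|=|\tau^{(r_i)}|$ for all $i$, then Lemma \ref{lem:levi} and Proposition \ref{prop:rect} give
\[
d_\lambda(\tau,\sigma)=\prod_i(\Til(\sigma^{(r_i)}):\Delta(\tau^{(r_i)}))=(\Til(\sigma):\Delta(\tau)).
\]
Otherwise the right side is zero. Suppose that $d_\lambda(\tau,\sigma)\neq0$. Then $y\leq w$, and \eqref{eq:dominance} gives $|\tau|=|\sigma|$ and $|\tau^{(r_1)}|\leq|\sigma^{(r_1)}|$. Any part of $\lambda$ can be chosen as $r_1$, and neither $d_\lambda(\tau,\sigma)$ nor $\sigma-\tau$ depends on this choice. So $|\tau^{(r)}|=|\sigma^{(r)}|$ for every part $r$, a contradiction.
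\end{proof}

\section{Structure of $p$-cells}
We now describe the $p$-cells in terms of tilting modules of $F_\lambda$.

\begin{thm}\label{thm:cells}
Let $x,y\in W$.
\begin{enumerate}[label=\textup{(\arabic*)}]
\item $x\sim_{LR}y$ if and only if $x,y$ have the same shape and $\sigma(x)\approx\sigma(y)$. If the shapes agree, then $x\leq_{LR}y$ if and only if $\sigma(x)\preceq\sigma(y)$.
\item $x\sim_Ly$ if and only if $Q(x)=Q(y)$ and $\sigma(x)\approx\sigma(y)$.
\item $x\sim_Ry$ if and only if $P(x)=P(y)$ and $\sigma(x)\approx\sigma(y)$.
\end{enumerate}
\end{thm}

Two lemmas precede the proof. Let $\cH_{<\lambda}$ be the span of the $b_u$ with $u$ strictly below $\tsc_\lambda$ in the ordinary two-sided Kazhdan--Lusztig preorder. Let $\cH_{\leq\lambda}$ be obtained by including $\tsc_\lambda$. Both are two-sided ideals.

If $I\subset L(u)\cap R(u)$, then $b_u\in\cH b_{w_I}\subset\cH_{\leq\lambda}$. Together with (A1) this gives
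\begin{equation}\label{eq:dichotomy}
I\subset L(u)\cap R(u)\ \Longrightarrow\ b_u\in\cH_{<\lambda}\ \text{ or }\ u=w_\lambda(\tau)\text{ for some }\tau.
\end{equation}
By (B1) and Theorem \ref{thm:coeff}, it follows that
\begin{equation}\label{eq:expansion}
\pb_{w_\lambda(\sigma)}\equiv\sum_\tau(\Til(\sigma):\Delta(\tau))\,b_{w_\lambda(\tau)}\pmod{\cH_{<\lambda}}.
\end{equation}

\begin{lem}\label{lem:ideal}
If $w\in\tsc_\lambda$, then $\pb_w\in\cH_{\leq\lambda}$. Consequently $\cH_{\leq\lambda}$ and $\cH_{<\lambda}$ are also spanned by the $\pb_u$ with $u$ in the corresponding sets, and the shape is constant on each two-sided $p$-cell.
\end{lem}
\begin{proof}
By (A2) and Lemma \ref{lem:move}, we have $w\sim_{LR}w_\lambda(\sigma)$ for some $\sigma$. So $\pb_w$ occurs in some product $\pb_u\,\pb_{w_\lambda(\sigma)}\,\pb_{u'}$, which lies in $\cH_{\leq\lambda}$ by \eqref{eq:expansion}. By the positivity in (B1) and (B2), each $b_z$ occurring in $\pb_w$ also occurs in this product. Hence $\pb_w\in\cH_{\leq\lambda}$. The rest follows by unitriangularity.
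\end{proof}

\begin{lem}\label{lem:anticell}
For $x=w_\lambda(\tau)$ and $y=w_\lambda(\sigma)$, the conditions $x\leq_Ly$, $x\leq_Ry$, $x\leq_{LR}y$, and $\tau\preceq\sigma$ are equivalent.
\end{lem}
\begin{proof}
Put $b=b_{w_I}=\pb_{w_I}$. Then $b^2=\pi b$, where $\pi$ is a monic self-dual Laurent polynomial of degree $\ell(w_I)$. Since $b_x\in\cH b$ and $b_y\in b\cH$, the coefficient of any $b_z$ in $b_xb_y$ is divisible by $\pi$. For $z\in\tsc_\lambda$ this coefficient is self-dual of degree at most $\ell(w_I)$, the value of Lusztig's $a$-function on $\tsc_\lambda$ \cite{Lus87}. So it equals $\pi$ times the corresponding structure constant of the asymptotic Hecke algebra. Now (A4), \eqref{eq:dichotomy}, and \eqref{eq:expansion} give, for all $\eta,\sigma$,
\begin{equation}\label{eq:product}
\pb_{w_\lambda(\eta)}\,\pb_{w_\lambda(\sigma)}\equiv\pi\sum_\zeta[\Til(\eta)\otimes\Til(\sigma):\Til(\zeta)]\;\pb_{w_\lambda(\zeta)}\pmod{\cH_{<\lambda}}.
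\end{equation}
Here the brackets denote multiplicity as a direct summand. In view of Lemma \ref{lem:ideal}, this shows that $\tau\preceq\sigma$ implies both $x\leq_Ly$ and $x\leq_Ry$.

Conversely, suppose that $\pb_x$ occurs in $\pb_u\,\pb_y\,\pb_{u'}$. Multiplication by $b$ on either side multiplies $\pb_x$ and $\pb_y$ by $\pi$. By (B2), $\pb_x$ therefore occurs in $(b\,\pb_u\,b)\,\pb_y\,(b\,\pb_{u'}\,b)$. The two outer factors are combinations of elements $\pb_z$ with $I\subset L(z)\cap R(z)$. By \eqref{eq:dichotomy} and Lemma \ref{lem:ideal}, $\pb_x$ occurs in $\pb_{w_\lambda(\eta)}\,\pb_y\,\pb_{w_\lambda(\eta')}$ for some $\eta,\eta'$. Then \eqref{eq:product} gives $\tau\preceq\sigma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cells}]
Moves preserve the shape, the two-sided $p$-cell, and the $\approx$-class of $\sigma$. So (1) follows from (A2) and Lemmas \ref{lem:ideal} and \ref{lem:anticell}.

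Suppose that $x\sim_Ly$. Then $x$ and $y$ have the same shape $\lambda$, and $R(x)=R(y)$. Choose right moves that bring $Q(x)$ to $\Ta_\lambda$. By Lemma \ref{lem:move} and induction, they can all be applied to $y$, and the two elements stay in a common left $p$-cell. At the end the right descent set of the image of $y$ contains $I$, so its $Q$-tabloid is also $\Ta_\lambda$. Undoing the moves and using (A2), we find that $Q(x)=Q(y)$.

To prove (2) we may therefore assume that $Q(x)=Q(y)$. By Lemma \ref{lem:move} we may further assume that this tabloid is $\Ta_\lambda$. Left moves preserve left $p$-cells, so we may apply them separately to $x$ and $y$ until $P(x)=P(y)=\Ta_\lambda$. Now Lemma \ref{lem:anticell} gives (2). The proof of (3) is symmetric.
\end{proof}

With (A1) we obtain a modular version of the theorem of Lusztig and Xi on canonical cells \cite{LX88}.

\begin{cor}
A two-sided $p$-cell of shape $\lambda$ contains exactly $n!/\prod_a\lambda_a!$ left $p$-cells. Its elements $w$ that are shortest in $\Sym_nw$ form a single right $p$-cell.
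\end{cor}

\section{Tensor ideals and iterated AMBC}
It remains to make the relation $\approx$ explicit. For $\kappa\in\Dom(GL_n)$ put $\kappa^\sharp=\kappa+(n,n-1,\dots,1)$, and write $\kappa^\sharp_a=pq_a+f_a$ with $f_a\in[1,p]$. Define $x_\kappa\in W_n$ by listing the numbers $a+nq_a$ in its window in order of decreasing $f_a$. Numbers with equal $f_a$ are listed in decreasing order.

\begin{defn}
For $w\in W_n$ of shape $\lambda$, the rooted tree $\tree(w)$ has its root labeled $\lambda$. For each $i$ with $m_i\geq2$, an edge marked $i$ joins the root to the root of $\tree(x_\kappa)$, where $\kappa=\sigma(w)^{(i)}\in\Dom(GL_{m_i})$.

A \emph{$p$-tree of rank $n$} is a finite rooted tree with vertices labeled by partitions, subject to two conditions. The root is labeled by a partition of $n$. A vertex labeled $(1^{m_1}2^{m_2}\cdots)$ has one child, on an edge marked $i$, for each $i$ with $m_i\geq2$, and this child is labeled by a partition of $m_i$ with all parts at most $p$.
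\end{defn}

\begin{thm}\label{thm:tree}
Let $p$ be any prime.
\begin{enumerate}[label=\textup{(\arabic*)}]
\item The map $\tree$ induces a bijection from the two-sided $p$-cells of $W_n$ to the $p$-trees of rank $n$. The left (resp.\ right) $p$-cells are the fibers of $(Q,\tree)$ (resp.\ $(P,\tree)$).
\item The map $\kappa\mapsto\tree(x_\kappa)$ induces a bijection from $\Dom(GL_n)/{\approx}$ to the $p$-trees of rank $n$ whose root label has all parts at most $p$.
\end{enumerate}
\end{thm}

We first interpret $x_\kappa$. Identify $\bZ^n$ with the functions $f\colon\bZ\to\bZ$ satisfying $f(a+n)=f(a)-p$, and let $W$ act by $wf=f\circ w^{-1}$. This is the usual action by permutations and by translations in $p\bZ^n$. A set of orbit representatives is
\[
\Sigma=\{f\mid p\geq f(1)\geq\dots\geq f(n)\geq1\}.
\]
The stabilizers $W_f$ for $f\in\Sigma$ are the standard Young subgroups with at most $p$ blocks. The element $x_\kappa$ is the longest one that carries a point $f\in\Sigma$ to $\kappa^\sharp$. For fixed $f$, the elements $x_\kappa$ that arise are exactly those $x$ that decrease on the blocks of $W_f$ and satisfy $x^{-1}(1)<\dots<x^{-1}(n)$. In other words, they are the $x$ that are longest in $xW_f$ and shortest in $\Sym_nx$.

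\begin{lem}\label{lem:finite}
For every $w$, the tree $\tree(w)$ is a $p$-tree. The shape of each $x_\kappa$ has all parts at most $p$.
\end{lem}
\begin{proof}
The window of $x_\kappa$ consists of at most $p$ decreasing runs, so its streams have density at most $p$. By (A1), only the finiteness of the tree remains to be proved.

The size of the label drops along an edge unless the label is a single column. For $n\geq2$ put $h(\kappa)=1+\min_a(\kappa_a-\kappa_{a+1})\geq1$. It suffices to show that
\begin{equation}\label{eq:drop}
h(\sigma(x_\kappa))=\floor{h(\kappa)/p}\qquad\text{if $x_\kappa$ has shape $(1^n)$.}
\end{equation}

Let $g(w)=\min_{a,b}\inv_w(a,b)$. It is unchanged by inversion and by shifts. A right star operation relates two elements $w$ and $ws_i$, where $w(i)<w(i+1)$ and one of $w(i-1),w(i+2)$ lies between these values. Passing to $ws_i$ raises $\inv_w(i,i+1)$ by one and permutes the other numbers $\inv_w(a,b)$. But $\inv_w(i,i+1)=\floor{(w(i+1)-w(i))/n}$ is at least $\inv_w(i-1,i+1)$ or $\inv_w(i,i+2)$, respectively. Hence all moves preserve $g$.

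For $\lambda=(1^n)$ we have $w_\lambda(\sigma)(a)=n+1-a+n\sigma_a$, so $g(w_\lambda(\sigma))=h(\sigma)$. By (A2), $g(w)=h(\sigma(w))$ for every $w$ of this shape. On the other hand, for $1\leq a<b\leq n$, the inversions of $x_\kappa^{-1}$ between the classes $a$ and $b$ correspond to the integers $k\geq1$ with $\kappa_a^\sharp-kp\geq\kappa^\sharp_b$. So $g(x_\kappa)=\floor{h(\kappa)/p}$, and \eqref{eq:drop} follows.
\end{proof}

When $p<n$ there are no regular weights, so we cannot compare tensor ideals with cells by wall-crossing in a regular block. We use the affine Schur algebra instead. Regard $\mathbb T=\bQ[X_1^{\pm1},\dots,X_n^{\pm1}]$ as the permutation module of $W$ on $\bZ^n$. With $e_f=\sum_{u\in W_f}u$, we have
\[
\mathbb T\simeq\bigoplus_{f\in\Sigma}\bQ[W]e_f,\qquad X^{wf}\mapsto we_f.
\]
Let $\mathbb S=\End_W(\mathbb T)$. The $W$-maps from the summand $f$ to the summand $f'$ are the right multiplications by elements of $\bQ[W]e_{f'}$.

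\begin{lem}\label{lem:schur}
The algebra $\mathbb S$ is generated by the projections onto the summands and by multiplication by symmetric Laurent polynomials.
\end{lem}
\begin{proof}
Let $\mathbb M$ be the endomorphism algebra of $\bQ[X^{\pm1}]$ over $\bQ[X^{\pm p}]$. Then $\mathbb S=(\mathbb M^{\otimes n})^{\Sym_n}$. In characteristic zero this algebra is generated by the image of the Lie algebra map $\delta(\phi)=\sum_a1\otimes\dots\otimes\phi\otimes\dots\otimes1$.

Let $\epsilon_j\in\mathbb M$ be the projection onto exponents congruent to $j$ modulo $p$. The elements $X^k\epsilon_j$ form a basis of $\mathbb M$. Now $\delta(X^k)$ is a power sum, and $\delta(\epsilon_j)$ is a scalar on each summand. So it suffices to show that the $X^k$ and the $\epsilon_j$ generate $\mathbb M$ as a Lie algebra. If $p\nmid k$, then the terms of $X^k=\sum_jX^k\epsilon_j$ have distinct weights for the $\epsilon_j$, so each term lies in the generated Lie algebra. Commutators of these terms give all $X^{kp}(\epsilon_j-\epsilon_{j'})$. Together with $X^{kp}$, these span the remaining basis elements.
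\end{proof}

Let $N_x$ be the image of $\pb_x|_{v=1}$ in $\mathrm{sgn}\otimes_{\Sym_n}\bQ[W]$. By (B1), the $N_x$ with $x$ shortest in $\Sym_nx$ form a basis, and the other $N_x$ vanish. Identify the rational Grothendieck group of $GL_n$ with $\mathrm{sgn}\otimes_{\Sym_n}\mathbb T$ by $[\Delta(\kappa)]\mapsto1\otimes X^{\kappa^\sharp}$. By Weyl's formula, tensoring with a module becomes multiplication by its character. In this notation, the tilting character formula of Riche and Williamson \cite[Theorem 8.9]{RW22} states that, for every prime $p$,
\begin{equation}\label{eq:RW}
[\Til(\kappa)]=N_{x_\kappa}\quad\text{in the summand }(\mathrm{sgn}\otimes_{\Sym_n}\bQ[W])e_f\text{ with }\kappa^\sharp\in Wf.
\end{equation}
For $GL_n$, see also the earlier work of Elias and Losev \cite{EL}.

\begin{prop}\label{prop:tensor}
For $\kappa,\nu\in\Dom(GL_n)$, we have $\nu\preceq\kappa$ if and only if $x_\nu\leq_Rx_\kappa$.
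\end{prop}
\begin{proof}
Let $f'\in\Sigma$ represent the orbit of $\nu^\sharp$. Suppose that $\Til(\nu)$ is a summand of $\Til(\kappa)\otimes\Til$ for a tilting module $\Til$. The character of $\Til$ lies in $\mathbb S$, so the $f'$-component of this product is $N_{x_\kappa}u$ for some $u\in\bQ[W]$. By \eqref{eq:RW}, $N_{x_\nu}$ occurs in it. Expanding $u$ in the elements $\pb_z|_{v=1}$ shows that $\pb_{x_\nu}$ occurs in some $\pb_{x_\kappa}\,\pb_z$.

Conversely, suppose that $\pb_{x_\nu}$ occurs in $\pb_{x_\kappa}\,\pb_z$. The element $e_{f'}$ is the specialization of a $p$-canonical basis element, and $N_{x_\nu}e_{f'}=|W_{f'}|N_{x_\nu}$. By (B2), $N_{x_\nu}$ occurs in $N_{x_\kappa}(\pb_z|_{v=1})e_{f'}$. Thus $[\Til(\nu)]$ occurs in an element of $\mathbb S\,[\Til(\kappa)]$.

The span of the $[\Til(\eta)]$ with $\eta\preceq\kappa$ is stable under the projections. It is also stable under tilting characters, which span the symmetric Laurent polynomials. By Lemma \ref{lem:schur} it is stable under $\mathbb S$. Hence $\nu\preceq\kappa$.
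\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:tree}]
By (A1), if $x_\kappa$ has shape $\lambda$, then $P(x_\kappa)=\Tc_\lambda$. So Proposition \ref{prop:tensor} and Theorem \ref{thm:cells} give
\begin{equation}\label{eq:equiv}
\kappa\approx\nu\iff x_\kappa\sim_Rx_\nu\iff x_\kappa\sim_{LR}x_\nu.
\end{equation}
All weights of $GL_1$ are equivalent. Hence Theorem \ref{thm:cells}(1) says that $y\sim_{LR}w$ if and only if the shapes agree and $x_{\sigma(y)^{(i)}}\sim_{LR}x_{\sigma(w)^{(i)}}$ whenever $m_i\geq2$. By induction on the size of $\tree(w)$, which is finite by Lemma \ref{lem:finite}, this is equivalent to $\tree(y)=\tree(w)$. The statements about the fibers in (1) and (2) now follow from Theorem \ref{thm:cells} and \eqref{eq:equiv}.

We prove surjectivity in (1) and (2) together, by induction on the size of the tree. Take a $p$-tree with root $\lambda$. By induction there is a $\sigma\in\Dom(F_\lambda)$ whose components give the subtrees at the children of the root. The element $w$ with coordinates $(\Tc_\lambda,\Ta_\lambda,\sigma)$ then has the given tree. If $\lambda_1\leq p$, then $W_I=W_f$ for some $f\in\Sigma$. By (A1), $w$ is longest in $wW_f$ and shortest in $\Sym_nw$. So $w=x_\kappa$ for some $\kappa$.
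\end{proof}

\begin{example}
Let $\kappa=(k,0)\in\Dom(GL_2)$ with $p^j\leq k+1<p^{j+1}$. The proof of Lemma \ref{lem:finite} shows that $\tree(x_\kappa)$ is a path of $j$ vertices labeled $(1,1)$, followed by one labeled $(2)$. We recover the familiar ideals generated by the Steinberg modules of $SL_2$.
\end{example}

\begin{example}
Let $w=[-1,3,10,-5,14,-3,18,7,2]\in W_9$. By \cite[Example 5.6]{KP}, it has shape $(3,3,3)$ and weight $\kappa=\sigma(w)=(2,1,0)$. Thus $\kappa^\sharp=(5,3,1)$.

For $p\geq5$ we get $x_\kappa=[1,2,3]$, of shape $(3)$. For $p=3$ we get $x_\kappa=[2,4,3]$, of shape $(2,1)$. For $p=2$ we get $x_\kappa=[7,5,3]$. One left star operation turns this into $[6,5,4]=w_{(1,1,1)}(1,1,1)$, so its weight is equivalent to $0$, and $x_0=[2,4,3]$. Therefore $\tree(w)$ is
\[
(3,3,3)\to(1,1,1)\to(2,1),\qquad(3,3,3)\to(2,1),\qquad(3,3,3)\to(3)
\]
for $p=2$, $p=3$, and $p\geq5$, respectively.
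\end{example}

\appendix
\section{$p$-cells of the non-extended affine symmetric group}
Let $W'=\{w\in W\mid\deg w=0\}$, the Coxeter group of type $\tilde A_{n-1}$. Its $p$-cells are defined using only the $\pb_u$ with $u\in W'$.

\begin{thm}
The left (resp.\ right) $p$-cells of $W'$ are the nonempty intersections of $W'$ with those of $W$. If $p\nmid m_i$ for some part $i$ of $\lambda$, then each two-sided $p$-cell of $W$ of shape $\lambda$ meets $W'$ in a single two-sided $p$-cell.
\end{thm}
\begin{proof}
The algebra $\cH$ is graded by $\deg$. So the one-sided preorders of $W$ restrict to those of $W'$, which proves the first assertion.

Let $E$ be the natural representation of the factor $GL_{m_i}$. As $p\nmid m_i$, the module $\Til(\sigma)$ is a summand of $\Til(\sigma)\otimes E\otimes E^*$. Hence each of $\Til(\sigma)\otimes E$ and $\Til(\sigma)\otimes E^*$ has a summand $\Til(\tau)$ with $\tau\approx\sigma$. Thus $|\tau|$ takes all integer values on each $\approx$-class.

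An element $z$ lies in $W'$ exactly when $|\rho(z)|=0$ \cite[Theorem 10.3]{CPY18}. So the given two-sided $p$-cell contains an element of $W'$ with any prescribed pair of tabloids. For $x,y\in W'$ in this cell, take such an element $z$ with $Q(z)=Q(x)$ and $P(z)=P(y)$. Then $x\sim_Lz\sim_Ry$ in $W'$.
\end{proof}

The hypothesis holds for every $\lambda$ when $p\nmid n$. It cannot be dropped: for $n=p=2$, the reflections $s_0$ and $s_1$ lie in one two-sided $p$-cell of $W$, but each forms a two-sided $p$-cell of $W'$.

\end{document}
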